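\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{rema}[subsection]{Remark}
\newtheorem{remas}[subsection]{Remarks}
\numberwithin{equation}{subsection}

\newcommand{\mA}{{\mathbb A}}
\newcommand{\mH}{{\mathbb H}}
\newcommand{\mL}{{\mathbb L}}
\newcommand{\mN}{{\mathbb N}}
\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mT}{{\mathbb T}}
\newcommand{\mV}{{\mathbb V}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cB}{{\mathscr B}}
\newcommand{\cC}{{\mathscr C}}
\newcommand{\cH}{{\mathscr H}}
\newcommand{\cQ}{{\mathscr Q}}
\newcommand{\co}{{\mathscr O}}
\newcommand{\ocC}{{\overline{\cC}}}
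\newcommand{\fg}{{\mathfrak g}}
\newcommand{\tz}{{\widetilde z}}
\newcommand{\rC}{{\rm C}}
\newcommand{\rH}{{\rm H}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Mat}{{\rm Mat}}
\newcommand{\End}{{\rm End}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Spa}{{\rm Spa}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\cyc}{{\rm cyc}}
\newcommand{\bRep}{{\bf Rep}}
\newcommand{\bHarm}{{\bf Harm}}

\begin{document}

\title[On the $p$-adic Simpson correspondence]
{On the $p$-adic Simpson correspondence:\\
genuine representations and harmonic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article classifies the {\em genuine} $p$-adic representations of the geometric fundamental
group of a smooth rigid analytic space in the neighbourhood of a classical point. The local
$p$-adic Simpson correspondence of Faltings \cite{faltings}, developed by Abbes and Gros \cite{ag}
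and by Tsuji \cite{tsuji}, compares Higgs modules with {\em generalized}, that is semi-linear,
representations. A genuine representation defines a generalized one but cannot be recovered from it,
and that correspondence does not say which Higgs modules arise in this way.

We show that genuine representations are the solutions of a $p$-adic form of Hitchin's equations.
Let $z=(z_1,\dots,z_d)$ be coordinates at a point of a smooth space over a complete algebraically
closed extension $C$ of $\mQ_p$. Let $U_1=(B_{\rm cris}^+)^{\varphi=p}$, which is an extension of $C$
by $\mQ_pt$. The main theorem \eqref{main} states that {\em the tensor category of germs of
$\mQ_p$-local systems is equivalent to the category of convergent matrix-valued forms
$A=\sum A_i(z)dz_i$, with Taylor coefficients in $U_1$, such that}
\[
t\,dA+A\wedge A=0,
\]
{\em the morphisms being the horizontal matrices with entries in the ring $\mQ_p\{z\}$ of convergent
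power series.} We call these objects {\em harmonic bundles}. The Higgs field of the local system is
the image of $A$ under $U_1\rightarrow C$. There is no Hodge--Tate, de Rham or nilpotence hypothesis,
and the local system need not descend to a discretely valued field. The coefficient field $\mQ_p$ may be
replaced by any commutative Banach $\mQ_p$-algebra, for instance by $C$.

Section~\ref{NC} fixes the notation, and Section~\ref{FFC} collects what we need about the
Fargues--Fontaine curve. In Section~\ref{HT} we extend the Higgs--Tate algebra of \cite{ag} over a
fundamental domain of that curve, and we give it a Frobenius which fixes the coordinates
\eqref{algebras}. Section~\ref{GC} computes its Galois cohomology \eqref{galois} and shows that it
trivializes every germ of representation \eqref{descent}. The correspondence is constructed in
Section~\ref{HB}, where we also compute the cohomology of an arbitrary germ by an explicit complex
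of differential forms \eqref{cohomology}. Section~\ref{HM} returns to Higgs modules. A germ of
$\mQ_p$-representation $V$ is determined by a Higgs field on $V\otimes_{\mQ_p}C\{z\}$, and on a curve
every such field occurs \eqref{framed}. This field computes the local monodromy group
\eqref{monodromy}. We then characterize the germs of Higgs modules which come from genuine
$\mQ_p$-representations, and prove that the spectral variety of any representation with coefficients
in $C$ is Lagrangian \eqref{image}. The last section gives the classification over a finite
extension $K$ of $\mQ_p$ \eqref{arithmetic}. It implies that the fibres of any $p$-adic local system
at the $K$-rational points form a locally analytic family of Galois representations \eqref{analytic}.

Fargues and Liu--Zhu \cite{lz} proposed that a $p$-adic local system should give a variation of
twistor structure over a product of the base with the Fargues--Fontaine curve. A harmonic bundle is
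such an object \eqref{twistor}, so that locally this functor exists and is an equivalence. The closest
earlier results, due to Howe \cite{howe}, Chen--Liu--Wang--Yu--Zhu \cite{clwyz} and Shimizu
\cite{shimizu}, are discussed in \ref{credit5}, \ref{credit6} and \ref{credit8}. Our correspondence is
local and is attached to a choice of coordinates. We do not address Faltings' global problem of
describing the Higgs bundles of genuine representations on a proper variety, for which see
\cite{faltings,xu,xz}.

\section{Notation and conventions}\label{NC}

{\em Banach spaces are taken over $\mQ_p$ and their norms are ultrametric. The norm of a Banach algebra
is submultiplicative and satisfies $\|1\|=1$. Matrices and cochains carry the supremum norm.
Group cohomology is continuous cohomology.}

\subsection{}\label{banach}
We fix a prime $p$, a complete algebraically closed extension $C$ of $\mQ_p$, with $|p|=p^{-1}$,
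an integer $d\geq 1$ and a commutative Banach $\mQ_p$-algebra $\Lambda$. For a Banach space $W$ we put
$W_\Lambda=W\widehat\otimes_{\mQ_p}\Lambda$. Every short exact sequence of Banach spaces splits
(\cite{schneider} \S10). Exact sequences of Banach spaces therefore remain exact after a completed
tensor product, and after passing to continuous functions on a profinite set.

\subsection{}\label{series}
Let $W$ be a Banach space, $x=(x_1,\dots,x_d)$ variables and $m\in\mZ$. We denote by
$W\langle x\rangle_m$ the space of series $\sum_{j\in\mN^d}a_jx^j$ with $a_j\in W$ and
$p^{-m|j|}\|a_j\|\rightarrow 0$, normed by the supremum of these numbers. We put
$W\{x\}=\bigcup_mW\langle x\rangle_m$. Consider the de Rham complexes of $W\langle x\rangle_m$ and
$W\langle x\rangle_{m+1}$, both augmented by $W$. The restriction map from the first to the second is
homotopic to zero by a continuous homotopy. In positive degrees this homotopy is contraction with the Euler
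field $\sum x_i\partial/\partial x_i$ followed by division by the total degree; in degree zero it is
evaluation at $0$. We call this fact the {\em Poincar\'e lemma}.

\begin{lem}\label{cauchy}
Let $W$ be a commutative Banach algebra, $\partial_i=\partial/\partial x_i$, and let
$A_1,\dots,A_d\in\Mat_r(W\langle x\rangle_m)$ satisfy $\partial_iA_j-\partial_jA_i+[A_i,A_j]=0$.
There is a unique $\Phi\in\Mat_r(W[[x]])$ with $\Phi(0)=1$ and $\partial_i\Phi=\Phi A_i$ for all $i$.
Put $\mu=\max(p^m,\|A_1\|,\dots,\|A_d\|)$. If $p^{m'}\geq p^2\mu$, then
$\Phi\in\GL_r(W\langle x\rangle_{m'})$.
\end{lem}

The formal statement is classical. By induction, $\partial^j\Phi=\Phi A^{(j)}$ with
$\|A^{(j)}\|\leq\mu^{|j|}$. The coefficient $A^{(j)}(0)/j!$ of $\Phi$ thus has norm at most
$(p\mu)^{|j|}$. Hence $\Phi$ has entries in $W\langle x\rangle_{m'}$ and $\|\Phi-1\|<1$ there.

\begin{lem}\label{h90}
Let $\iota,\varphi\colon\cA\rightarrow\cA'$ be homomorphisms of norm $\leq1$ between Banach algebras,
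not necessarily commutative. Let $\kappa\geq1$ be such that every $y\in\cA'$ can be written
$\varphi(x)-\iota(x)$ with $\|x\|\leq\kappa\|y\|$. Then every $F\in\cA'$ with $\|F-1\|<\kappa^{-1}$ is
of the form $\iota(G)\varphi(G)^{-1}$ with $G\in\cA^\times$.
\end{lem}

Write $F=1+y$ and choose $x$ with $\varphi(x)-\iota(x)=-y$ and $\|x\|\leq\kappa\|y\|<1$. Then
\[
\iota(1+x)^{-1}F\varphi(1+x)-1=\iota(1+x)^{-1}y\varphi(x)
\]
has norm at most $\kappa\|y\|^2$. We iterate, and take for $G$ the product of the factors $1+x$.

\section{Reminders on the Fargues--Fontaine curve}\label{FFC}

\subsection{}\label{annulus}
Let $p^\flat$ and $\varepsilon$ be the elements of $C^\flat$ given by compatible systems of $p$-power
roots of $p$ and of primitive $p$-power roots of unity. Let $S$ be a perfectoid $C$-algebra with its
spectral norm. We put $|x|=|x^\sharp|$ for $x\in S^\flat$, and $\mA(S)={\rm W}(S^{\flat\circ})$.
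For $s>0$, the formula
\[
\Big|\sum_kp^k[x_k]\Big|_s=\sup_kp^{-k}|x_k|^s
\]
defines a submultiplicative norm on $\mA(S)[1/p[p^\flat]]$, and $|\varphi(x)|_s=|x|_{ps}$
(\cite{kl1} \S5.1). Each Witt component of $[x]-[y]$ is an integral polynomial in $x,y$ divisible
by $x-y$. Therefore
\begin{equation}\label{teich}
\big|[x]-[y]-[x-y]\big|_s\leq\sup_{k\geq1}p^{-k}|x-y|^{s/p^k}\qquad(x,y\in S^{\flat\circ}).
\end{equation}

We fix a rational number $a$ with $1/p<a<1$. We denote by $B(S)$ the completion of
$\mA(S)[1/p[p^\flat]]$ for the norm $\max(|\ |_a,|\ |_{pa})$, and by $B'(S)$ its completion for
$|\ |_a$. The identity, the Frobenius and Fontaine's map induce homomorphisms of norm $\leq1$
\[
\iota,\varphi\colon B(S)\rightarrow B'(S),\qquad \theta\colon B(S)\rightarrow S,
\]
which are functorial in $S$. We put $B=B(C)$, $B'=B'(C)$, and $q^\beta=[\varepsilon^\beta]$ for
$\beta\in\mQ_p$. We often omit $\iota$ from the notation.

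\begin{lem}\label{estimates}
\begin{itemize}
\item[{\rm (i)}] We have $\|q-1\|<p^{-1/(p-1)}$. The element $t=\log q$ satisfies the same inequality,
and $t\in(q-1)B^\times$, $\varphi(t)=pt$. For $b\in\mZ_p$ we have $q^b=\exp(bt)$ and
$\|(q^b-1)/t\|\leq|b|$.
\item[{\rm (ii)}] For $\beta\in\mQ_p-\mZ_p$, the element $q^\beta-1$ is invertible in $B$, and
$\|(q^\beta-1)^{-1}\|\leq\|(q^{1/p}-1)^{-1}\|$.
\item[{\rm (iii)}] The element $t$ is invertible in $B'$. Multiplication by $t$ on $B(S)$ is bounded
below, uniformly in $S$, and $\theta$ induces an isomorphism $B(S)/tB(S)\simeq S$.
\end{itemize}
\end{lem}

Let $s\in\{a,pa\}$, so that $1/p<s<p$ and $s\neq1$. Recall that $|\varepsilon-1|=p^{-p/(p-1)}$.

(i) The first inequality follows from \eqref{teich} and $s>1/p$. The other assertions follow from
the usual estimates for the series $\log$ and $\exp$.

(ii) As $s<p$, we have $k+\frac{s}{(p-1)p^k}>\frac{s}{p-1}$ for all $k\geq1$. By \eqref{teich},
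$q^{1/p}-1=[\varepsilon^{1/p}-1](1+y)$ with $\|y\|<1$. This element is thus invertible.
It is divisible by $q^\beta-1$ in $\mA(C)$, whose elements have norm $\leq1$.

(iii) The kernel of the surjection $\theta\colon\mA(S)\rightarrow S^\circ$ is generated by
$\xi=[p^\flat]-p$, and also by $(q-1)/(q^{1/p}-1)$. Hence $t\in\xi B^\times$. We have
$|\xi x|_s=\max(p^{-s},p^{-1})|x|_s$, and $\xi$ is invertible in $B'$ because $|p/[p^\flat]|_a<1$.
This proves the first two assertions and shows that $\xi B(S)$ is closed. Let $x\in\ker(\theta)$ and let
$x'\in\mA(S)[1/p[p^\flat]]$. There is $y\in\mA(S)[1/p]$ with $\theta(y)=\theta(x')$ and
$\|y\|\leq p|\theta(x')|\leq p\|x-x'\|$. As $x'-y\in\xi B(S)$ and $x'$ can be taken arbitrarily close to
$x$, we get $x\in\xi B(S)$.

\subsection{}\label{constant}
By \ref{estimates} we can, and do, fix an integer $c\geq2$ such that $p^c>\|(q^{1/p}-1)^{-1}\|$ and such
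that, for all $S$ and all $x$ in $B(S)$ or $B'(S)$,
\begin{equation}\label{divide}
\|x\|\leq p^{c-1}\|tx\|.
\end{equation}

\subsection{}\label{curve}
The relative Fargues--Fontaine curve $X_S$ is obtained by gluing, along $\varphi$, the two ends of the
annulus whose ring is $B(S)$. The cohomology of $\co(k)$ on $X_S$ is therefore that of the complex
$p^{-k}\varphi-\iota\colon B(S)\rightarrow B'(S)$. We use the following results (\cite{ff};
\cite{fs} \S II.2, in particular II.2.5). For every integer $k\geq0$ there is an exact sequence
\begin{equation}\label{ffk}
0\longrightarrow U_k\longrightarrow B\xrightarrow{\ p^{-k}\varphi-\iota\ }B'\longrightarrow0,
\end{equation}
where $U_k=(B^+_{\rm cris})^{\varphi=p^k}$. We have $U_0=\mQ_p$ and an exact sequence
\begin{equation}\label{ff1}
0\longrightarrow\mQ_pt\longrightarrow U_1\stackrel{\theta}{\longrightarrow}C\longrightarrow0.
\end{equation}
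Finally, the cohomology of $\co$ on $X_S$ is the pro-\'etale cohomology of $\mQ_p$ on
$\Spa(S,S^\circ)$. In particular, if this space is connected and all its finite \'etale covers split,
we have an exact sequence
\begin{equation}\label{ffS}
0\longrightarrow\mQ_p\longrightarrow B(S)\xrightarrow{\ \varphi-\iota\ }B'(S)\longrightarrow0.
\end{equation}

\section{Higgs--Tate algebras with Frobenius}\label{HT}

\subsection{}\label{tori}
A choice of coordinates $z=(z_1,\dots,z_d)$ identifies the germ of a smooth rigid space over $C$ at a
classical point with the germ of affine space at $0$. For an integer $n\geq0$ we put
\[
T_n=1+p^{-n}z,\qquad R_n=C\langle T_{n,1}^{\pm1},\dots,T_{n,d}^{\pm1}\rangle .
\]
Here and below, operations on $d$-tuples are performed componentwise. The affinoid torus $\mT_n$ with
ring $R_n$ lies between the closed polydiscs of radii $p^{-n-1}$ and $p^{-n}$. The $\mT_n$ thus form a
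decreasing basis of neighbourhoods of $0$.

Let $\Delta_n=\pi_1(\Spec(R_n),0)$. Let $S_n$ be the completion, for the spectral norm, of the inductive
limit of the pointed connected finite \'etale $R_n$-algebras, and let $e\colon S_n\rightarrow C$ be its
base point. We have homomorphisms $\Delta_{n+1}\rightarrow\Delta_n$ and equivariant maps
$S_n\rightarrow S_{n+1}$ compatible with $e$. Scaling $z$ by powers of $p$ identifies the pairs
$(\Delta_n,S_n)$ with one another.

The ring $S_n$ contains $R_n^\infty=C\langle T_n^{\pm1/p^\infty}\rangle$, where the roots are normalized by
$e(T_{n,i}^{1/p^k})=1$. We put
\[
\tau_n=[T_n^\flat]\in\mA(S_n)^d,\qquad \tz_n=p^n(\tau_n-1),
\]
so that $\theta(\tz_n)=z$, $e(\tz_n)=0$ and $\|\tz_n\|\leq p^{-n}$. There is a surjection
$\chi_n\colon\Delta_n\rightarrow\Gamma=\mZ_p^d$ such that $\gamma(\tau_n)=q^{\chi_n(\gamma)}\tau_n$.
We denote its kernel by $\Sigma_n$. By almost purity and tilting (\cite{scholze} \S7), $S_n$ is
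perfectoid, and $S_n^\flat$ is the completed union of finite Galois covers of $R_n^{\infty\flat}$ whose
groups are the finite quotients of $\Sigma_n$. Idempotents and finite \'etale covers of a completed
inductive limit come from a finite stage, so \eqref{ffS} is exact for $S=S_n$.

\begin{lem}\label{contract}
Let $n$ be an integer $\geq0$.
\begin{itemize}
\item[{\rm (i)}] Every open subgroup of $\Delta_n$ contains the image of $\Delta_{n'}$ for $n'$ large.
\item[{\rm (ii)}] For $x\in B(S_n)_\Lambda$, the norm of the image of $x-e(x)$ in $B(S_{n'})_\Lambda$
tends to $0$ as $n'\rightarrow\infty$. The same holds for $B'$.
\end{itemize}
\end{lem}

A finite \'etale cover of $\mT_n$ splits over a small polydisc, which gives (i). On the sheet through the
base point, a function $f$ on the cover is a convergent power series in $z$. Hence the norm of $f-e(f)$ in
$S_{n'}$ tends to $0$. By density this holds for all $f\in S_n$. Applying it to the elements
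$(x^{1/p^k})^\sharp$, we obtain the same statement for $x\in S_n^{\flat\circ}=\varprojlim S_n^\circ/p$.
By \eqref{teich} it holds for $[x]$, and (ii) follows by density.

\subsection{}\label{algebras}
Let $w_n$ be a $d$-tuple of variables. We put
\begin{equation}\label{defC}
\cC_n=B(S_n)_\Lambda\langle w_n\rangle_{n-c},\qquad \cC'_n=B'(S_n)_\Lambda\langle w_n\rangle_{n-c},
\qquad z=\tz_n+tw_n.
\end{equation}
The last formula makes $\cC_n$ an algebra over $B_\Lambda\langle z\rangle_{n-c}$, and $\cC_n'$ an algebra over
$B'_\Lambda\langle z\rangle_{n-c}$. We now extend the natural operations on $B(S_n)$ to $\Lambda$-linear
operations on $\cC_n$, by requiring that they {\em fix $z$}.

(a) The group $\Delta_n$ acts continuously and isometrically on $\cC_n$ and $\cC'_n$ by
\begin{equation}\label{action}
\gamma(w_n)=w_n-p^n\tau_n(q^{\chi_n(\gamma)}-1)/t.
\end{equation}
The second term has norm at most $p^{-n}$, by \ref{estimates}(i).

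(b) The transition maps $\cC_n\rightarrow\cC_{n+1}$ and $\cC'_n\rightarrow\cC'_{n+1}$ are given by
\[
w_n\mapsto w_{n+1}+(\tz_{n+1}-\tz_n)/t .
\]
The quotient exists by \ref{estimates}(iii), and it has norm at most $p^{c-1-n}$ by \eqref{divide}.

(c) We have the obvious map $\iota\colon\cC_n\rightarrow\cC'_n$, and the Frobenius
$\varphi\colon\cC_n\rightarrow\cC'_{n+1}$ given by
\[
\varphi(w_n)=p^{-1}\big(w_{n+1}+(\tz_{n+1}-\varphi(\tz_n))/t\big).
\]
This element has norm at most $p^{c-n}$, again by \eqref{divide}.

Since $t$ is not a zero divisor, each of these continuous homomorphisms is determined by its effect on
the coefficients and on $z$. It follows that the transition maps, $\iota$ and $\varphi$ are equivariant,
and that $\iota$ and $\varphi$ commute with the transition maps.

The derivations $\partial_i=\partial/\partial w_{n,i}$ commute with the group actions, with the transition
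maps and with $\iota$. They induce $t\,\partial/\partial z_i$ on power series in $z$, and
\begin{equation}\label{phider}
\varphi\circ\partial_i=p\,\partial_i\circ\varphi .
\end{equation}
We extend $e$ to $\cC_n\rightarrow B_\Lambda$ and $\cC'_n\rightarrow B'_\Lambda$ by $e(w_n)=0$. Then $e(z)=0$, and
$e$ commutes with the transition maps, $\iota$ and $\varphi$.

\subsection{}\label{limits}
We put
\[
\cC=\varinjlim\cC_n,\qquad\cC'=\varinjlim\cC'_n,\qquad
\cH=\{f\in\cC\ |\ \varphi(f)=\iota(f)\ {\rm in}\ \cC'\}.
\]
Thus $\cH$ is a $\Lambda\{z\}$-subalgebra of $\cC$. We write $\Delta$ for the projective system
$(\Delta_n)$. If $M$ is the limit of an inductive system of topological $\Delta_n$-modules $M_n$, we put
\[
\rH^i(\Delta,M)=\varinjlim\rH^i(\Delta_n,M_n),\qquad M^\Delta=\rH^0(\Delta,M)\subset M.
\]
The transition maps are not assumed to be injective. An identity between elements of $M$ is said to hold
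{\em for $\gamma\in\Delta$} if, for $n$ large, it holds in $M_n$ for all $\gamma\in\Delta_n$.

\begin{rema}\label{higgstate}
For $\Lambda=\mQ_p$ the quotient $\cC_n/t\cC_n$ is $\ocC_n=S_n\langle w_n\rangle_{n-c}$. In terms of
$u=w_n/(p^nT_n)$ it is the ring $S_n\langle u\rangle_{-c}$, with the action $\gamma(u)=u-\chi_n(\gamma)$.
This is the completed Higgs--Tate algebra of thickness $c-\frac1{p-1}$ of (\cite{ag} 11.6, 12.1, 12.2), with $p$
inverted, formed for the affinoid $\mT_n$ and the deformation defined by its toric chart. The coordinates $y_i$
of {\em loc.\ cit.} are $\theta(t/\xi)u_i$, and its Higgs field is $\sum\partial_i\otimes t^{-1}dz_i$.
We trivialize Tate twists by $\varepsilon$, and so drop the factor $t^{-1}$.
\end{rema}

\section{Galois cohomology}\label{GC}

\begin{lem}\label{decomplete}
Let $\cB_n=B_\Lambda\langle\tau_n^{\pm1}\rangle\subset B(S_n)_\Lambda$. For every $i\geq0$, the maps
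\[
\rH^i(\Gamma,\cB_n)\rightarrow\rH^i(\Delta_n,B(S_n)_\Lambda),\qquad
\rH^i(\Gamma,\cB_n\langle w_n\rangle_{n-c})\rightarrow\rH^i(\Delta_n,\cC_n)
\]
are bijective. The same holds with $B'$ in place of $B$.
\end{lem}

We treat the second map. The proof for the first is obtained by omitting $w_n$, and the proof for $B'$ is
identical.

Let $S'\subset S_n$ be a finite Galois cover of $R_n^\infty$. Its tilt is almost \'etale over that of
$R_n^\infty$, so there is $y\in S'^{\flat\circ}$ of trace $\varpi=(p^\flat)^{1/p}$. Then
$\Tr[y]\in[\varpi]+p\mA(R_n^\infty)$. As $\|[\varpi]^{-1}\|<p$, the element $\Tr[y]$ is invertible, and
$x=[y]/\Tr[y]\in B(S')$ has trace $1$ and norm at most $p$. Cup product with $x$ gives a contracting
homotopy, of norm at most $p$, of the cochain complex of ${\rm Gal}(S'/R_n^\infty)$ with values in $B(S')$,
augmented by $B(R_n^\infty)$ (\cite{tate} \S3.2). By \eqref{teich}, the union of these complexes is dense in
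the augmented complex $B(R_n^\infty)\rightarrow\rC^\bullet(\Sigma_n,B(S_n))$. The latter is therefore exact, by
successive approximation. As $\Sigma_n$ fixes $w_n$, it follows from \ref{banach} that $\cC_n$ is
$\Sigma_n$-acyclic, with invariants $N=B(R_n^\infty)_\Lambda\langle w_n\rangle_{n-c}$. The Hochschild--Serre
argument, which applies by \ref{banach}, gives $\rH^i(\Gamma,N)=\rH^i(\Delta_n,\cC_n)$.

The monomials $\tau_n^\alpha$, for $\alpha\in\mZ[1/p]^d$, form an orthonormal basis of $B(R_n^\infty)$ over $B$.
This follows from the corresponding statement for $R_n^{\infty\flat}$ over $C^\flat$ and from the inequality
$|[x+y]-[x]-[y]|_s\leq p^{-1}\max(|x|,|y|)^s$. We obtain a $\Gamma$-stable decomposition
\[
N=\cB_n\langle w_n\rangle_{n-c}\oplus N_1\oplus\dots\oplus N_d,
\]
where $N_j$ involves those $\alpha$ for which $j$ is the first index with $\alpha_j\notin\mZ$.
Let $\gamma_1,\dots,\gamma_d$ be the standard basis of $\Gamma$. Let $\gamma_j^0$ be the operator which acts as
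$\gamma_j$ on the coefficients and fixes $w_n$. On $N_j$ the operator $\gamma_j^0-1$ is diagonal, with entries
$q^{\alpha_j}-1$. By \ref{estimates}(ii) and \ref{constant}, it has an inverse of norm $<p^c$.
By \eqref{action}, $\|\gamma_j-\gamma_j^0\|\leq p^{-c}$. Hence $\gamma_j-1$ is invertible on $N_j$.
The cohomology of $\Gamma$ is computed by the Koszul complex of $\gamma_1-1,\dots,\gamma_d-1$
(\cite{ag} 3.25), so that of $N_j$ vanishes in all degrees.

\subsection{}\label{auxiliary}
Fix $n$ and write $\tau$, $w$, $T$ for $\tau_n$, $w_n$, $1+p^{-n}z$. For an integer $k\geq1$, consider the ring
\[
\cQ^{(k)}=B_\Lambda\langle\tau-1\rangle_k\langle w\rangle_{n+k}.
\]
By \ref{estimates}(i), the formulas of \ref{tori} and \eqref{action} define an action of $p^k\Gamma$ on $\cQ^{(k)}$.
The restriction map $\cB_n\langle w\rangle_{n-c}\rightarrow\cQ^{(k)}$ is equivariant.

By \ref{contract}(ii), the norms of $\tau-1$ and of $w=w_{n'}+(\tz_{n'}-\tz_n)/t$ in $\cC_{n'}$ tend to $0$
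as $n'\rightarrow\infty$. By \ref{contract}(i), $\chi_n(\Delta_{n'})$ is eventually contained in any given
open subgroup of $\Gamma$. For $n'$ large, we therefore have a $\Delta_{n'}$-equivariant factorization of the
transition map
\begin{equation}\label{factor}
\cB_n\langle w\rangle_{n-c}\longrightarrow\cQ^{(k)}\longrightarrow\cC_{n'}.
\end{equation}

In $\cQ^{(k)}$ we have the elements $z=p^n(\tau-1)+tw$ and
\[
u=t^{-1}\log(T/\tau)=\sum_{j\geq1}\frac{(-t)^{j-1}}{j}\Big(\frac{w}{p^n\tau}\Big)^j .
\]
Their norms are at most $p^{-n-k}$ and $p^{-k}$. The inverse substitution is $\tau=T\exp(-tu)$,
$w=p^nT(1-\exp(-tu))/t$, and it satisfies the analogous bounds. Hence
\begin{equation}\label{zu}
\cQ^{(k)}=B_\Lambda\langle z\rangle_{n+k}\langle u\rangle_k .
\end{equation}
In these coordinates an element $b\in p^k\Gamma$ fixes $z$ and sends $u$ to $u-b$.

\begin{prop}\label{galois}
We have $\cC^\Delta=B_\Lambda\{z\}$ and $\rH^i(\Delta,\cC)=0$ for $i\geq1$. More precisely, for every $n$ there
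is a continuous homomorphism $\cC_n^{\Delta_n}\rightarrow B_\Lambda\langle z\rangle_{n+1}$ through which the
transition map $\cC_n^{\Delta_n}\rightarrow\cC_{n'}$ factors for $n'$ large. The same holds for $\cC'$ and $B'$.
\end{prop}

The map $B_\Lambda\{z\}\rightarrow\cC$ is injective. Indeed, applying $e$ to the coefficients of the image of
$f(z)$ in $\cC_n$ gives the series $f(tw_n)$. By \ref{decomplete},
$\cC_n^{\Delta_n}=(\cB_n\langle w\rangle_{n-c})^\Gamma$. This ring maps to $(\cQ^{(1)})^{p\Gamma}$, which is
$B_\Lambda\langle z\rangle_{n+1}$ by \eqref{zu}. With \eqref{factor}, this proves the assertions in degree $0$.

Let $i\geq1$. By \ref{decomplete} and \eqref{factor}, the map
$\rH^i(\Delta_n,\cC_n)\rightarrow\rH^i(\Delta_{n'},\cC_{n'})$ factors, for $n'$ large, through
\begin{equation}\label{zero}
\rH^i(p^4\Gamma,\cQ^{(1)})\longrightarrow\rH^i(p^4\Gamma,\cQ^{(2)}).
\end{equation}
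On both rings, the $j$-th generator of $p^4\Gamma$ acts by $\exp(\delta_j)$, where
$\delta_j=-p^4\partial/\partial u_j$ has norm at most $p^{-2}$. The operators $(\exp(\delta_j)-1)/\delta_j$ are
invertible and commute with one another. They identify the Koszul complexes computing the two sides of
\eqref{zero} with the de Rham complexes in the variables $u$, compatibly with restriction.
The map \eqref{zero} is then zero by the Poincar\'e lemma \eqref{series}. The proof for $\cC'$ is the same.

\begin{prop}\label{descent}
Let $\rho\colon\Delta_n\rightarrow\GL_r(\Lambda)$ be a continuous homomorphism. There is $\Phi\in\GL_r(\cC)$ such
that $e(\Phi)=1$ and $\rho(\gamma)\gamma(\Phi)=\Phi$ for $\gamma\in\Delta$.
\end{prop}

Let $K^\bullet=\rC^\bullet(\Delta_n,\Mat_r(B(S_n)_\Lambda))$, and let
$L^\bullet=\rC^\bullet(\Gamma,\Mat_r(\cB_n))$, which is a closed subcomplex stable under the cup product.
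We denote classes in $K^\bullet/L^\bullet$ by a bar. This quotient is exact by \ref{decomplete}. By the open mapping
theorem, there is $\kappa\geq1$ such that, for every $x\in K^1$, there is $h\in K^0$ with
\begin{equation}\label{strict}
\|h\|\leq\kappa\|\bar x\|,\qquad\|\bar x-d\bar h\|\leq\kappa\|d\bar x\|.
\end{equation}
By scaling \eqref{tori}, we may take $\kappa$ independent of $n$. Fix $\eta>0$ with $\kappa\eta<1$ and
$\eta<p^{-1/(p-1)}$. Increasing $n$, we may assume by \ref{contract}(i) that $\|\rho-1\|\leq\eta/\kappa$.

Let $f=1+x$ be a multiplicative $1$-cocycle with $x\in K^1$, $\|x\|\leq\eta$ and $\kappa\|\bar x\|\leq\eta$.
The cocycle relation reads $dx+x\cup x=0$, so $\|d\bar x\|\leq\eta\|\bar x\|$. Choose $h$ as in \eqref{strict}, and
put $f_1(\gamma)=(1+h)f(\gamma)\gamma(1+h)^{-1}=1+x_1(\gamma)$. We have
\[
x_1(\gamma)=\big(x(\gamma)-dh(\gamma)+hx(\gamma)\big)\big(1+\gamma(h)\big)^{-1}.
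\]
It follows that $\|x_1\|\leq\eta$ and $\|\bar x_1\|\leq\kappa\eta\|\bar x\|$. We start from $f=\rho$ and iterate.
In the limit we obtain $G\in\GL_r(B(S_n)_\Lambda)$ and a continuous cocycle $g\colon\Gamma\rightarrow\GL_r(\cB_n)$
such that
\[
G\rho(\gamma)\gamma(G)^{-1}=g(\chi_n(\gamma)),\qquad\|g-1\|\leq\eta .
\]

Let $b\in\Gamma$ act on $\Mat_r(\cB_n)$ by $b*M=g(b)b(M)$. Each of these operators differs from the identity by an
operator of norm at most $\max(\eta,\|q-1\|)<p^{-1/(p-1)}$. The logarithms $\nu_j$ of the operators $\gamma_j*$
thus commute and have norm $<p^{-1/(p-1)}$, and $b*=\exp(\sum b_j\nu_j)$. Put
\[
\Psi=\sum_{j\in\mN^d}\frac{u^j}{j!}\,\nu^j(1)\in\Mat_r(\cB_n\langle u\rangle_0).
\]
Then $\|\Psi-1\|<1$. If we let $b$ act on the variables by $u\mapsto u-b$, we have $g(b)b(\Psi)=\Psi$.
By \ref{auxiliary} there are $\Delta_{n'}$-equivariant maps
$\cB_n\langle u\rangle_0\rightarrow\cQ^{(1)}\rightarrow\cC_{n'}$ for $n'$ large. The matrix
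$\Phi_0=G^{-1}\Psi\in\GL_r(\cC_{n'})$ satisfies $\rho(\gamma)\gamma(\Phi_0)=\Phi_0$ for all
$\gamma\in\Delta_{n'}$. We take $\Phi=\Phi_0e(\Phi_0)^{-1}$.

\begin{remas}\label{credit5}
(i)\ Proposition \ref{galois} is a counterpart, over $B$, of Tsuji's computation of the Galois cohomology of the
Higgs--Tate algebra (\cite{ag} 11.7). The first half of the proof of \ref{descent} is Faltings' descent of small
representations (\cite{faltings}; \cite{ag} \S14), carried out by the approximation method of Kedlaya and Liu
(\cite{kl2} \S5).

(ii)\ Correspondences between semi-linear representations over period rings and connections are due to Liu and Zhu
\cite{lz} over $B_{\rm dR}$, to Morrow and Tsuji \cite{mt} over $A_{\inf}$, and to Chen, Liu, Wang, Yu and Zhu
\cite{clwyz} for small objects over Robba rings. Proposition \ref{descent} is a local statement of this kind.
To reach genuine representations we shall use the Frobenius of \ref{algebras}(c). It fixes $z$, and it is defined
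only after shrinking the neighbourhood.
\end{remas}

\section{Harmonic bundles}\label{HB}

\subsection{}\label{germs}
We denote by $\bRep_\Lambda(\Delta)$ the inductive limit of the categories of continuous representations of the groups
$\Delta_n$ on finite free $\Lambda$-modules. A morphism is thus a linear map which is $\Delta_n$-equivariant for $n$
large. For $\Lambda=\mQ_p$ this is the category of germs at $0$ of \'etale $\mQ_p$-local systems, since such a local
system has a lattice near $0$.

A {\em $t$-connection} on a finite free $B_\Lambda\{z\}$-module $M$ is a family of additive maps
$D_1,\dots,D_d\colon M\rightarrow M$ such that $D_i(fm)=t\frac{\partial f}{\partial z_i}m+fD_i(m)$. It is
{\em integrable} if the $D_i$ commute. In a basis we have $D_i=t\,\partial/\partial z_i+A_i$, and integrability reads
\begin{equation}\label{hitchin}
t\Big(\frac{\partial A_j}{\partial z_i}-\frac{\partial A_i}{\partial z_j}\Big)+[A_i,A_j]=0\qquad(1\leq i,j\leq d).
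\end{equation}

\begin{defi}\label{harmonic}
A {\em harmonic bundle} with coefficients in $\Lambda$ is a finite free $\Lambda\{z\}$-module $H$, together with an
integrable $t$-connection $D$ on $H\otimes_{\Lambda\{z\}}B_\Lambda\{z\}$ such that, for all $i$,
\[
D_i(H)\subset H\otimes_{\Lambda\{z\}}U_{1,\Lambda}\{z\}.
\]
A morphism is a $\Lambda\{z\}$-linear map compatible with the $D_i$. We denote by $\bHarm_\Lambda$ the resulting tensor
category.
\end{defi}

In a basis, a harmonic bundle is thus a solution of \eqref{hitchin} in $\Mat_r(U_{1,\Lambda}\{z\})$.

\begin{rema}\label{twistor}
The space $t^{-1}U_1$ consists of the functions on the Fargues--Fontaine curve with at most a simple pole at the point
$\infty$ defined by $\theta$. So $d+t^{-1}\sum A_idz_i$ is a family of flat connections on a fixed bundle,
parametrized by that curve, with a simple pole at $\infty$. Over the complex numbers, Hitchin's equations \cite{hitchin}
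say that the connections $\nabla+\lambda^{-1}\vartheta+\lambda\vartheta^*$ are flat. This is the same condition with
the twistor line in place of the Fargues--Fontaine curve \cite{simpson}, whence the terminology.
\end{rema}

\begin{lem}\label{periods}
\begin{itemize}
\item[{\rm (i)}] We have $\cH\cap\cC^\Delta=\Lambda\{z\}$.
\item[{\rm (ii)}] The elements of $\cH$ killed by all the $\partial_i$ are those of $\Lambda$.
\item[{\rm (iii)}] Every $F\in\Mat_r(B'_\Lambda\{z\})$ with $F(0)=1$ is of the form $\iota(G)\varphi(G)^{-1}$, with
$G\in\GL_r(B_\Lambda\{z\})$ and $G(0)=1$.
\item[{\rm (iv)}] Every $F\in\Mat_r(\varinjlim B'(S_n)_\Lambda)$ with $e(F)=1$ is of the form
$\iota(G)\varphi(G)^{-1}$, with $G\in\GL_r(\varinjlim B(S_n)_\Lambda)$.
\end{itemize}
\end{lem}

On $B_\Lambda\{z\}$ the maps $\iota$ and $\varphi$ act on the coefficients. Hence (i) follows from \ref{galois} and
\eqref{ffk}. The common kernel of the $\partial_i$ on $\cC_n$ is $B(S_n)_\Lambda$, so (ii) follows from \eqref{ffS}.

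By \eqref{ffk}, the hypothesis of \ref{h90} holds for $\cA=\Mat_r(B_\Lambda\langle z\rangle_m)$, with a constant $\kappa$
independent of $m$. In the situation of (iii), the norm of $F-1$ tends to $0$ as $m\rightarrow\infty$. We thus obtain $G$.
Then $\iota(G(0))=\varphi(G(0))$, so $G(0)\in\GL_r(\Lambda)$, and we replace $G$ by $GG(0)^{-1}$.

By \eqref{ffS} and scaling, the hypothesis of \ref{h90} also holds for $\cA=\Mat_r(B(S_n)_\Lambda)$, with $\kappa$
independent of $n$. So (iv) follows from \ref{contract}(ii).

\begin{prop}\label{reptoharm}
Let $\rho\colon\Delta_n\rightarrow\GL_r(\Lambda)$ be a continuous homomorphism. There are $\Phi\in\GL_r(\cH)$ and a
solution $(A_i)$ of \eqref{hitchin} in $\Mat_r(U_{1,\Lambda}\{z\})$ such that
\begin{equation}\label{frame}
\rho(\gamma)\gamma(\Phi)=\Phi\quad(\gamma\in\Delta),\qquad\partial_i\Phi=\Phi A_i\quad(1\leq i\leq d).
\end{equation}
\end{prop}

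Let $\Phi_0$ be given by \ref{descent}, and put $F=\iota(\Phi_0)^{-1}\varphi(\Phi_0)\in\GL_r(\cC')$. As $\rho$ takes its
values in $\GL_r(\Lambda)$, the matrix $F$ is $\Delta$-invariant. By \ref{galois} it has entries in $B'_\Lambda\{z\}$, and
$F(0)=e(F)=1$. Write $F=\iota(G)\varphi(G)^{-1}$ as in \ref{periods}(iii), and put $\Phi=\Phi_0G$. Then
$\varphi(\Phi)=\iota(\Phi)$, and $\Phi$ satisfies the first relation of \eqref{frame}.

The matrices $A_i=\Phi^{-1}\partial_i\Phi$ are $\Delta$-invariant, so they have entries in $B_\Lambda\{z\}$.
By \eqref{phider} we have $\varphi(A_i)=p\,\iota(A_i)$, so their Taylor coefficients lie in $U_{1,\Lambda}$.
They satisfy \eqref{hitchin} because the $\partial_i$ commute.

\begin{prop}\label{harmtorep}
Let $(A_i)$ be a solution of \eqref{hitchin} in $\Mat_r(U_{1,\Lambda}\{z\})$. There are $\Phi\in\GL_r(\cH)$, an integer $n$
and a continuous homomorphism $\rho\colon\Delta_n\rightarrow\GL_r(\Lambda)$ which satisfy \eqref{frame}.
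\end{prop}

Choose $m\geq0$ such that the $A_i$ have entries in $B_\Lambda\langle z\rangle_m$. For $n\geq m$, the matrices
$A_i(\tz_n+tw_n)$ have entries in $B(S_n)_\Lambda\langle w_n\rangle_m$, and their norms are bounded independently of $n$.
By \eqref{hitchin} they satisfy the hypothesis of \ref{cauchy} in the variables $w_n$. The integer $m'$ of that lemma can be
chosen independently of $n$. For $n\geq m'+c$ we thus obtain $\Phi_0\in\GL_r(\cC_n)$ with $\partial_i\Phi_0=\Phi_0A_i$ and
$e(\Phi_0)=1$.

By \eqref{phider} and the relation $\varphi(A_i)=p\,\iota(A_i)$, the matrices $\iota(\Phi_0)$ and $\varphi(\Phi_0)$ satisfy the
same differential equations. Hence $F=\iota(\Phi_0)\varphi(\Phi_0)^{-1}$ is killed by the $\partial_i$, and so has entries in
$B'(S_{n+1})_\Lambda$. Moreover $e(F)=1$. Write $F=\iota(G)\varphi(G)^{-1}$ as in \ref{periods}(iv), and put
$\Phi=G^{-1}\Phi_0$. Then $\Phi\in\GL_r(\cH)$ and $\partial_i\Phi=\Phi A_i$.

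Increasing $n$, we may assume that $\Phi\in\GL_r(\cC_n)$, that these equations hold in $\cC_n$, and that
$\varphi(\Phi)=\iota(\Phi)$ in $\cC'_{n+1}$. For $\gamma\in\Delta_{n+1}$, the matrix $\gamma(\Phi)$ has the same properties.
The image $\rho(\gamma)$ of $\Phi\gamma(\Phi)^{-1}$ in $\GL_r(\cC_{n+1})$ therefore has entries in $B(S_{n+1})_\Lambda$ and is
killed by $\varphi-\iota$. By \eqref{ffS} it lies in $\GL_r(\Lambda)$. The map $\rho$ is a continuous cocycle with invariant
values, hence a homomorphism.

\subsection{}\label{functors}
For $V\in\bRep_\Lambda(\Delta)$ and $H\in\bHarm_\Lambda$ we put
\begin{eqnarray}
\mH(V)&=&(V\otimes_\Lambda\cH)\cap(V\otimes_\Lambda\cC)^\Delta,\\
\mV(H)&=&\{x\in H\otimes_{\Lambda\{z\}}\cH\ |\ D_i(x)=0\ {\rm for\ all}\ i\}.
\end{eqnarray}
Here $D_i$ is extended to $H\otimes_{\Lambda\{z\}}\cC$ by the Leibniz rule with respect to $\partial_i$. We give $\mH(V)$ the
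operators induced by $1\otimes\partial_i$, and $\mV(H)$ the action of $\Delta$ induced by its action on $\cC$.

\begin{teo}\label{main}
The functors $\mH$ and $\mV$ are mutually quasi-inverse equivalences of tensor categories between $\bRep_\Lambda(\Delta)$ and
$\bHarm_\Lambda$. For every $V$, the canonical map
\begin{equation}\label{comparison}
\mH(V)\otimes_{\Lambda\{z\}}\cH\longrightarrow V\otimes_\Lambda\cH
\end{equation}
is bijective. It induces, through $e$, an isomorphism of tensor functors $\mH(V)/(z)\simeq V$.
\end{teo}

Let $V=(\Lambda^r,\rho)$ and $H=(\Lambda\{z\}^r,(A_i))$, and suppose that $\Phi\in\GL_r(\cH)$ satisfies \eqref{frame}. Then $\Phi$
is an isomorphism $H\otimes\cH\rightarrow V\otimes\cH$. Its extension to $\cC$ is $\Delta$-equivariant and carries $D_i$ to
$1\otimes\partial_i$. By \ref{periods}(i), it identifies $H$ with $\mH(V)$. By \ref{periods}(ii), it identifies $\mV(H)$ with $V$.
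By \ref{reptoharm} and \ref{harmtorep}, every $V$ and every $H$ belongs to such a pair. Hence both functors take their values in
the stated categories, and \eqref{comparison} and the analogous map for $\mV(H)$ are bijective. Taking horizontal elements,
respectively invariants, in these two maps gives functorial isomorphisms $\mV(\mH(V))\simeq V$ and $\mH(\mV(H))\simeq H$.

If $\Phi$ and $\Phi'$ satisfy \eqref{frame} for two pairs, then $\Phi\otimes\Phi'$ satisfies it for their tensor product. The
canonical map $\mH(V)\otimes\mH(V')\rightarrow\mH(V\otimes V')$ is therefore bijective. Finally, $e$ maps $\cH$ to $\Lambda$ by
\eqref{ffk}, and it kills $z$. This gives the last assertion.

\subsection{}\label{complex}
Let $\Omega^k$ be the $k$-th exterior power of $\bigoplus_i\mQ_pdz_i$. For $H\in\bHarm_\Lambda$, the operator $\sum D_i\,dz_i$
makes $H\otimes_{\Lambda\{z\}}B_\Lambda\{z\}\otimes\Omega^\bullet$ a complex. As $U_1U_k\subset U_{k+1}$ and $t\in U_1$, it has a
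subcomplex
\begin{equation}\label{dolbeault}
H\longrightarrow H\otimes_{\Lambda\{z\}}U_{1,\Lambda}\{z\}\otimes\Omega^1\longrightarrow\cdots\longrightarrow
H\otimes_{\Lambda\{z\}}U_{d,\Lambda}\{z\}\otimes\Omega^d .
\end{equation}

\begin{teo}\label{cohomology}
For every $V\in\bRep_\Lambda(\Delta)$ and every $i\geq0$, the group $\rH^i(\Delta,V)$ is canonically isomorphic to the $i$-th
cohomology group of the complex \eqref{dolbeault} of $H=\mH(V)$.
\end{teo}

Give $V\otimes_\Lambda\cC_n\otimes\Omega^\bullet$ the differential $\sum\partial_i\,dz_i$, and put
\[
\mathscr K^\bullet=\varinjlim{\rm Tot}\ \rC^\bullet(\Delta_n,V\otimes_\Lambda\cC_n\otimes\Omega^\bullet).
\]
We have morphisms of complexes
\[
\varinjlim\rC^\bullet(\Delta_n,V\otimes_\Lambda B(S_n)_\Lambda)\longrightarrow\mathscr K^\bullet
\longleftarrow H\otimes_{\Lambda\{z\}}B_\Lambda\{z\}\otimes\Omega^\bullet .
\]
The transition map $\cC_n\rightarrow\cC_{n+1}$ factors through $B(S_{n+1})_\Lambda\langle w_{n+1}\rangle_{n-c}$. The Poincar\'e
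lemma \eqref{series} thus shows that the left arrow is a quasi-isomorphism. By \eqref{frame}, the $\Delta_n$-module
$V\otimes\cC_n$ is isomorphic to $\cC_n^r$ for $n$ large. So the right arrow is a quasi-isomorphism, by \ref{galois}.

The same holds with $B'$ and $\cC'$. The map $\iota$ is a morphism from the first diagram to the second. By \eqref{phider}, so is
the map equal to $p^{-k}\varphi$ on forms of degree $k$. We take the homotopy fibre of their difference. On the left we obtain
$\varinjlim\rC^\bullet(\Delta_n,V)$, by \eqref{ffS}. On the right we obtain \eqref{dolbeault}, by \eqref{ffk}.

\begin{remas}\label{credit6}
(i)\ Let $d=1$, $\Lambda=\mQ_p$, and let $\rho=\left(\begin{smallmatrix}1&\chi_0\\0&1\end{smallmatrix}\right)$ be the Kummer
representation. Choose $\alpha\in U_1$ with $\theta(\alpha)=1$. Then \eqref{frame} holds with
\[
\Phi=\begin{pmatrix}1&(\alpha\log(1+z)-\log\tau_0)/t\\0&1\end{pmatrix},\qquad
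A=\begin{pmatrix}0&\alpha/(1+z)\\0&0\end{pmatrix}.
\]

(ii)\ For $V=\mQ_p$ and $i\geq1$, Theorem \ref{cohomology} gives the closed $i$-forms with coefficients in $C\{z\}$. This agrees
with the computations of Colmez and Nizio{\l} \cite{cn} and of Le Bras \cite{lebras}.

(iii)\ Howe \cite{howe} has constructed a fully faithful functor from local systems on a smooth space over a discretely valued
field to twistors on a thickened relative Fargues--Fontaine curve. His construction is global, and his twistors are defined on
perfectoid test objects. Theorem \ref{main} is local. On the other hand it covers all geometric local systems, and it is an
equivalence with a category defined by a system of differential equations in $z$.
\end{remas}

\section{Higgs modules of genuine representations}\label{HM}

\subsection{}\label{higgs}
A {\em Higgs module} is here a finite free $C\{z\}$-module $E$ with commuting endomorphisms $\vartheta_1,\dots,\vartheta_d$.
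We write $\vartheta=\sum\vartheta_idz_i$. Let $\ocC=\varinjlim\ocC_n$ \eqref{higgstate}. Proposition \ref{galois}, for
$\Lambda=\mQ_p$, and the long exact sequence of multiplication by $t$ give $\ocC^\Delta=C\{z\}$.

Suppose that $\Lambda$ is a closed subfield of $C$, and extend $\theta$ linearly over $\Lambda$ to maps
$B_\Lambda\rightarrow C$ and $\cC\rightarrow\ocC$. For $V\in\bRep_\Lambda(\Delta)$ we put
\[
E(V)=(V\otimes_\Lambda\ocC)^\Delta,\qquad\vartheta_i=1\otimes\partial_i .
\]
By \ref{higgstate}, this is the construction of (\cite{ag} 12.8), applied to the germ of the generalized representation defined
by $V$. Applying $\theta$ to \eqref{frame}, we obtain
\begin{equation}\label{residue}
E(V)\simeq\mH(V)\otimes_{\Lambda\{z\}}C\{z\},\qquad\vartheta_i=\theta(A_i).
\end{equation}

\subsection{}\label{radial}
In \ref{radial}--\ref{monodromy} we take $\Lambda=\mQ_p$, and we fix a continuous linear form $\ell\colon U_1\rightarrow\mQ_p$
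with $\ell(t)=1$. Let $H$ be a harmonic bundle. Consider the operator $\sum z_i(1\otimes\ell)D_i$ on $H$. In a basis it is
\[
\sum z_i\,\partial/\partial z_i+\beta,\qquad\beta=\sum z_i\ell(A_i).
\]
In terms of homogeneous components, its kernel is defined by $jh_j=-\sum_{k=1}^j\beta_kh_{j-k}$ for $j\geq1$. On a polydisc on
which $\|\beta\|\leq1$, this gives $\|h_j\|\leq\|h_0\|/|j!|$, so every formal solution converges. The kernel thus maps
bijectively onto $H/(z)$. We obtain a trivialization $H=(H/(z))\otimes\mQ_p\{z\}$, compatible with morphisms and tensor
products, in which
\begin{equation}\label{gauge}
\sum z_i\ell(A_i)=0.
\end{equation}
By \ref{main} and \eqref{residue}, every $V\in\bRep_{\mQ_p}(\Delta)$ acquires in this way a Higgs field $\vartheta_V$ on
$V\otimes_{\mQ_p}C\{z\}$.

We call {\em framed Higgs module} a finite-dimensional $\mQ_p$-vector space $V$ with a Higgs field on $V\otimes_{\mQ_p}C\{z\}$.
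A morphism is a $\mQ_p$-linear map which commutes with the Higgs fields.

\begin{lem}\label{liealgebra}
Let $V$ be a finite-dimensional $\mQ_p$-vector space, $\fg\subset\End(V)$ a Lie subalgebra, and $(A_i)$ a solution of
\eqref{hitchin} and \eqref{gauge} in $\End(V)\otimes U_1\{z\}$. If $\theta(A_i)\in\fg\otimes C\{z\}$ for all $i$, then
$A_i\in\fg\otimes U_1\{z\}$ for all $i$.
\end{lem}

By \eqref{ff1}, the class of $\sum A_idz_i$ modulo $\fg$ is $tY$, where $Y$ is a form with coefficients in
$(\End(V)/\fg)\otimes\mQ_p\{z\}$. By \eqref{gauge}, the contraction of $Y$ with the Euler field vanishes. Suppose $Y\neq0$,
and let $Y_k$ be its first non-zero homogeneous component, with coefficients of degree $k$. The terms of degree $<k$ of the
$A_i$ lie in $\fg\otimes U_1$, so those of the $[A_i,A_j]$ lie in $\fg\otimes B$. The terms of degree $k-1$ in \eqref{hitchin}
then give $dY_k=0$. By Cartan's formula $(k+1)Y_k=0$, a contradiction.

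\begin{teo}\label{framed}
The tensor functor $V\mapsto(V,\vartheta_V)$, from $\bRep_{\mQ_p}(\Delta)$ to framed Higgs modules, is fully faithful.
A subspace $W\subset V$ is stable under $\Delta_n$ for $n$ large if and only if $W\otimes C\{z\}$ is stable under $\vartheta_V$.
If $d=1$, the functor is an equivalence of categories.
\end{teo}

If $W$ is a subrepresentation, then $W\otimes C\{z\}$ is stable by functoriality. Conversely, if $W\otimes C\{z\}$ is stable, we
apply \ref{liealgebra} to the stabilizer $\fg$ of $W$. It shows that $W\otimes\mQ_p\{z\}$ is a harmonic subbundle of $\mH(V)$.
By \ref{main} it comes from a morphism of representations with image $W$. This proves the second assertion. The first follows by
applying it to the graph of a linear map.

Let $d=1$ and let $(V,\vartheta_1dz)$ be a framed Higgs module. By \eqref{ff1}, $\theta$ restricts to a topological isomorphism
$\ker(\ell)\rightarrow C$. Let $A_1\in\End(V)\otimes\ker(\ell)\{z\}$ be the lift of $\vartheta_1$. It satisfies \eqref{gauge},
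and \eqref{hitchin} is an empty condition. The image under $\mV$ of this harmonic bundle is the required representation.

\begin{cor}\label{monodromy}
Let $(V,\rho)\in\bRep_{\mQ_p}(\Delta)$. For $n$ large, the Zariski closure of $\rho(\Delta_n)$ is the smallest algebraic subgroup
$G\subset\GL(V)$ over $\mQ_p$ such that $\vartheta_V$ has coefficients in $\Lie(G)\otimes C\{z\}$. In particular, the germ $V$ is
trivial if and only if the Higgs field of $E(V)$ vanishes.
\end{cor}

The Zariski closures decrease with $n$, so they are eventually constant. By Chevalley's theorem, any algebraic subgroup $G$ is the
stabilizer of a subspace $W$ in a direct sum of tensor constructions on $V$, and $\Lie(G)$ is the stabilizer of $W$ in $\End(V)$.
By \ref{framed}, we thus have $\rho(\Delta_n)\subset G$ for $n$ large if and only if $\vartheta_V$ has coefficients in
$\Lie(G)\otimes C\{z\}$.

\begin{prop}\label{triples}
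Let $\Lambda$ be arbitrary. The functor $H\mapsto(H\otimes B_\Lambda\{z\},D,H/(z))$ is an equivalence from $\bHarm_\Lambda$ to
the category of triples $(M,D,V)$, where $M$ is a finite free $B_\Lambda\{z\}$-module, $D$ is an integrable $t$-connection on $M$,
and $V$ is the $\Lambda$-span of a basis of $M/(z)$.
\end{prop}

For full faithfulness, we pass to internal Hom's and consider a horizontal $f\in H\otimes B_\Lambda\{z\}$ with $f(0)\in H/(z)$.
Then $\iota(f)$ and $\varphi(f)$ are horizontal elements of $H\otimes B'_\Lambda\{z\}$ with the same value at $0$. As $t$ is
invertible in $B'$, they are equal. Hence $f\in H$.

Let $(M,D,V)$ be a triple, and let $(A_i)$ be the matrices of $D$ in a basis of $M$ which lifts a basis of $V$. Both
$(\iota(A_i))$ and $(p^{-1}\varphi(A_i))$ are solutions of \eqref{hitchin} over $B'_\Lambda\{z\}$. By \ref{cauchy}, there are
$\Psi,\Psi'\in\GL_r(B'_\Lambda\{z\})$, equal to $1$ at the origin, such that
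\[
t\,\partial\Psi/\partial z_i=\Psi\,\iota(A_i),\qquad t\,\partial\Psi'/\partial z_i=\Psi'\,p^{-1}\varphi(A_i).
\]
By \ref{periods}(iii), there is $G\in\GL_r(B_\Lambda\{z\})$ with $G(0)=1$ and $\Psi\iota(G)=\Psi'\varphi(G)$. Call this common
value $\Theta$. After the change of basis $G$, the matrices of $D$ become $A_i'=G^{-1}A_iG+tG^{-1}\partial G/\partial z_i$.
Both $\iota(A'_i)$ and $p^{-1}\varphi(A'_i)$ are equal to $t\Theta^{-1}\partial\Theta/\partial z_i$. So the $A_i'$ have entries in
$U_{1,\Lambda}\{z\}$.

\subsection{}\label{eigen}
Let $(E,\vartheta)$ be a Higgs module, and let $\mathscr F$ be an algebraic closure of the fraction field of $C\{z\}$. The
derivations $\partial/\partial z_i$ extend uniquely to $\mathscr F$. The {\em eigenvalues} of $\vartheta$ are the forms
$\lambda=\sum\lambda_idz_i$, where $(\lambda_i)\in\mathscr F^d$ is a joint eigenvalue of the $\vartheta_i$. Their graphs make up
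the spectral variety in the cotangent bundle. This variety is Lagrangian exactly when all the eigenvalues are closed.

\begin{teo}\label{image}
Let $(E,\vartheta)$ be a Higgs module of rank $r$.
\begin{itemize}
\item[{\rm (i)}] It is isomorphic to $E(V)$ for some $V\in\bRep_{\mQ_p}(\Delta)$ if and only if it is the reduction modulo $t$ of
a finite free $B\{z\}$-module with an integrable $t$-connection. This is always the case if $d=1$.
\item[{\rm (ii)}] If it is isomorphic to $E(V)$ for some $V\in\bRep_C(\Delta)$, then the eigenvalues of $\vartheta$ are closed.
\item[{\rm (iii)}] Suppose that the $\vartheta_i(0)$ have $r$ distinct joint eigenvalues. If the eigenvalues of $\vartheta$ are
closed, then $E\simeq E(V)$ for some $V\in\bRep_{\mQ_p}(\Delta)$.
\end{itemize}
\end{teo}

(i) The first assertion follows from \ref{main}, \ref{triples} and \eqref{residue}, and the second from \ref{framed}.

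(ii) Let $(A_i)$ be the matrices of $\mH(V)$. For $v\in\mQ_p^d$ put $A_v=\sum v_iA_i$, and define $\vartheta_v$, $\lambda_v$ and
$\delta_v=\sum v_i\partial/\partial z_i$ likewise. For all $v,v'$ and $m\geq0$ we have $\Tr(A_v^m[A_v,A_{v'}])=0$. As $t$ is not a
zero divisor in $B_C\{z\}$, equation \eqref{hitchin} gives $\Tr(A_v^m(\delta_vA_{v'}-\delta_{v'}A_v))=0$. Applying $\theta$,
we get
\begin{equation}\label{trace}
\Tr\big(\vartheta_v^m(\delta_v\vartheta_{v'}-\delta_{v'}\vartheta_v)\big)=0.
\end{equation}
Let $\lambda$ be an eigenvalue, $\pi\in\Mat_r(\mathscr F)$ the projector on its generalized eigenspace, and $r_\lambda$ the rank of
$\pi$. For any derivation $\delta$ we have $\delta\pi=\pi(\delta\pi)(1-\pi)+(1-\pi)(\delta\pi)\pi$. Since $\pi$ commutes with
$\vartheta_v$, this gives $\Tr((\delta\pi)\vartheta_v)=0$. Differentiating $\Tr(\pi\vartheta_v)=r_\lambda\lambda_v$, we obtain
$\Tr(\pi\,\delta\vartheta_v)=r_\lambda\delta\lambda_v$.

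If $v$ lies outside a finite union of proper subspaces, it separates the eigenvalues, and $\pi$ is a polynomial in $\vartheta_v$
with coefficients in $\mathscr F$. Then \eqref{trace} gives $r_\lambda(\delta_v\lambda_{v'}-\delta_{v'}\lambda_v)=0$. Such vectors
$v$ span $\mQ_p^d$, so $d\lambda=0$.

(iii) The ring $C\{z\}$ is henselian, so $E$ is a direct sum of Higgs modules of rank one. Their Higgs fields are closed, hence of
the form $df$ with $f\in C\{z\}$. By \eqref{ff1}, $f$ lifts to some $\widetilde f\in U_1\{z\}$. Then $d\widetilde f$ is a solution
of \eqref{hitchin} of rank one, and we conclude by \ref{main} and \eqref{residue}.

\begin{remas}\label{credit7}
(i)\ The hypothesis on the $\vartheta_i(0)$ cannot be dropped from \ref{image}(iii). Take $d=3$, $\omega=dz_1+z_2dz_3$ and
$\vartheta=N\omega$, where $N\in\Mat_2(\mQ_p)$ is nilpotent and non-zero. Modulo $t^2$, a lift of $\vartheta$ has a matrix of the
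form $N\omega+t\alpha$. Integrability gives $N\,d\omega+N\omega\wedge\alpha+\alpha\wedge N\omega=0$ modulo $t$. Taking the
exterior product with $\omega$, we get $\omega\wedge d\omega=0$, which is false.

(ii)\ Theorem \ref{framed} was suggested by the description of harmonic maps by holomorphic potentials, due to Dorfmeister, Pedit
and Wu \cite{dpw}. The proof of \ref{triples} is a form of Dwork's trick. Corollary \ref{monodromy} is a geometric analogue of Sen's
theorem on the Lie algebra of inertia \cite{sen}. For the related question of recognizing the representations with zero Higgs field
on a proper curve, see \cite{dk}.

(iii)\ Statement \ref{image}(ii) is an involutivity property of the kind proved by Gabber \cite{gabber}. For coefficients in $C$ the
$t$-connection is defined over $B\widehat\otimes_{\mQ_p}C$. The trace identity is what allows us to specialize from
$C\widehat\otimes_{\mQ_p}C$ to $C$.
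\end{remas}

\section{Arithmetic representations}\label{AR}

\subsection{}\label{setupK}
Let $K$ be a finite extension of $\mQ_p$, $G_K$ its absolute Galois group and $\chi_\cyc$ the cyclotomic character. We suppose that
$C$ is the completed algebraic closure of $K$, and we take $\Lambda=\mQ_p$. The group
$\Pi_n=\pi_1(\Spec(K\langle T_n^{\pm1}\rangle),0)$ is an extension of $G_K$ by $\Delta_n$, and it acts continuously on $S_n$.
As in \ref{algebras}, this action extends to $\cC_n$ and $\cC'_n$ so as to fix $z$. It commutes with the transition maps, $\iota$
and $\varphi$. Since $\sigma(t)=\chi_\cyc(\sigma)t$, we have
\begin{equation}\label{sigmader}
\sigma\circ\partial_i=\chi_\cyc(\sigma)\,\partial_i\circ\sigma\qquad(\sigma\in\Pi_n).
\end{equation}
We define $\bRep_{\mQ_p}(\Pi)$ as in \ref{germs}. If $V$ is a representation of $\Pi_n$ and $y\in\mT_n(K)$, we denote by $V_y$ its
fibre at $y$, which is a representation of $G_K$.

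Let $H$ be a harmonic bundle with matrices $(A_i)$. A {\em $G_K$-structure} on $H$ is a linear action of $G_K$, given for some $m$
by a continuous homomorphism $\varrho\colon G_K\rightarrow\GL_r(\mQ_p\langle z\rangle_m)$, such that
\begin{equation}\label{equivariant}
t\,\partial\varrho(\sigma)/\partial z_i+A_i\varrho(\sigma)=\chi_\cyc(\sigma)^{-1}\varrho(\sigma)\sigma(A_i).
\end{equation}
This means that the connection $t^{-1}D$ is $G_K$-equivariant.

\begin{teo}\label{arithmetic}
The functor $\mH$ induces an equivalence between $\bRep_{\mQ_p}(\Pi)$ and the category of harmonic bundles with a $G_K$-structure.
If $V$ corresponds to $(H,\varrho)$, then for every sufficiently small $y\in\mQ_p^d$ the representation $V_y$ is isomorphic to the
specialization of $\varrho$ at $z=y$.
\end{teo}

Let $\rho\colon\Pi_n\rightarrow\GL_r(\mQ_p)$ be continuous, and let $\Phi$ and $(A_i)$ be attached to its restriction to $\Delta_n$
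by \ref{reptoharm}. We may assume that $\Phi\in\GL_r(\cC_n)$, that \eqref{frame} holds in $\cC_n$, and that
$\varphi(\Phi)=\iota(\Phi)$ in $\cC'_{n+1}$. Define $\varrho$ by
\begin{equation}\label{link}
\rho(\sigma)\sigma(\Phi)=\Phi\varrho(\sigma)\qquad(\sigma\in\Pi_n).
\end{equation}
It is a continuous cocycle which is trivial on the normal subgroup $\Delta_n$. It therefore factors through $G_K$ and takes its
values in $\GL_r(\cC_n^{\Delta_n})$. By \ref{galois}, it defines a continuous map $G_K\rightarrow\GL_r(B\langle z\rangle_{n+1})$.
Its values lie in $\GL_r(\cH)$, so they have Taylor coefficients in $\mQ_p$, and $\varrho$ is a homomorphism. Differentiating
\eqref{link} and using \eqref{sigmader}, we obtain \eqref{equivariant}.

Conversely, let $(A_i)$ and $\varrho$ be given, and let $\Phi$ be as in \ref{harmtorep}. For $n$ large, define $\rho$ by
\eqref{link}. By \eqref{equivariant} and \eqref{sigmader}, the matrix $\rho(\sigma)$ is killed by the $\partial_i$. It is also killed
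by $\varphi-\iota$. As at the end of the proof of \ref{harmtorep}, $\rho$ is thus a continuous homomorphism
$\Pi_{n+1}\rightarrow\GL_r(\mQ_p)$. The two constructions are mutually inverse. By \eqref{link}, a morphism of
$\bRep_{\mQ_p}(\Delta)$ commutes with the $\rho(\sigma)$ if and only if its image under $\mH$ commutes with the $\varrho(\sigma)$.
This proves the first assertion.

By \ref{galois}, there is $n'>n+c$ such that \eqref{link} holds in $\cC_{n'}$ for all $\sigma\in\Pi_{n'}$, with $\varrho(\sigma)$
regarded as a power series in $z$. Let $y\in p^{n'+1}\mZ_p^d$, and choose a point $e_y\colon S_{n'}\rightarrow C$ above $y$. It
determines a section $s_y\colon G_K\rightarrow\Pi_{n'}$ such that $e_y\circ s_y(\sigma)=\sigma\circ e_y$, and $V_y$ is
$\rho\circ s_y$. We extend $e_y$ to $\cC_{n'}\rightarrow B$ and $\cC'_{n'}\rightarrow B'$ by
\[
e_y(w_{n'})=(y-e_y(\tz_{n'}))/t .
\]
This is legitimate by \ref{estimates}(iii) and \eqref{divide}, and it gives $e_y(z)=y$. As $y$ is fixed by $\varphi$ and by $G_K$,
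the extended map is compatible with $\iota$, $\varphi$ and the actions of $G_K$. Hence $P=e_y(\Phi)$ lies in $\GL_r(\mQ_p)$.
Applying $e_y$ to \eqref{link}, we get $\rho(s_y(\sigma))P=P\varrho(\sigma)(y)$ for all $\sigma\in G_K$.

\begin{cor}\label{analytic}
Let $X$ be a smooth rigid analytic space over $K$, and let $\mL$ be an \'etale local system of free $\mZ_p$-modules of rank $r$ on $X$.
Every point of the $\mQ_p$-analytic manifold $X(K)$ lies in a chart $\mZ_p^N\rightarrow X(K)$ for which there is a continuous
homomorphism
\[
\varrho\colon G_K\longrightarrow\GL_r(\mQ_p\langle z_1,\dots,z_N\rangle)
\]
whose specialization at every $y\in\mZ_p^N$ is isomorphic to the Galois representation $\mL_y\otimes_{\mZ_p}\mQ_p$.
\end{cor}

We may assume that $X$ is a polydisc of dimension $d'\geq1$ and that the point is its centre. Put $N=d'[K:\mQ_p]$. A basis of $K$ over
$\mQ_p$ defines a $K$-linear map from affine $N$-space to affine $d'$-space which is bijective from $\mQ_p^N$ onto $K^{d'}$. We pull
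$\mL$ back to a neighbourhood of the origin by this map, apply \ref{arithmetic} with $d=N$, and rescale the coordinates.

\begin{rema}\label{credit8}
For coefficients in $\mZ_l$ with $l\neq p$, Kisin \cite{kisin} proved that the representations $\mL_y$ are locally constant in $y$.
For de Rham local systems, a $p$-adic analogue is Shimizu's theorem that they become horizontal semistable near every classical point
\cite{shimizu}. Theorem \ref{arithmetic} and Corollary \ref{analytic} make no assumption on the fibres.
\end{rema}

\begin{thebibliography}{99}

\bibitem{ag} A.~Abbes, M.~Gros, {\em Sur la correspondance de Simpson $p$-adique. I: \'etude locale}, preprint (2011); English
version in A.~Abbes, M.~Gros, T.~Tsuji, {\em The $p$-adic Simpson correspondence}, Ann. of Math. Stud. 193 (2016), Chapter~II.

\bibitem{clwyz} Z.~Chen, R.~Liu, Y.~Wang, J.~Yu, X.~Zhu, {\em A $p$-adic Riemann--Hilbert correspondence over Robba rings},
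arXiv:2610.21065.

\bibitem{cn} P.~Colmez, W.~Nizio{\l}, {\em On the cohomology of the affine space}, in $p$-adic Hodge theory, Simons Symposia,
Springer (2020).

\bibitem{dk} C.~Deninger, D.~Kamlesh, {\em A remark on the vanishing of Higgs fields in the $p$-adic Simpson correspondence},
arXiv:2508.13685.

\bibitem{dpw} J.~Dorfmeister, F.~Pedit, H.~Wu, {\em Weierstrass type representation of harmonic maps into symmetric spaces},
Comm. Anal. Geom. 6 (1998).

\bibitem{faltings} G.~Faltings, {\em A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005).

\bibitem{ff} L.~Fargues, J.-M.~Fontaine, {\em Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique},
Ast\'erisque 406 (2018).

\bibitem{fs} L.~Fargues, P.~Scholze, {\em Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{gabber} O.~Gabber, {\em The integrability of the characteristic variety}, Amer. J. Math. 103 (1981).

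\bibitem{hitchin} N.~Hitchin, {\em The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem{howe} S.~Howe, {\em Inscription, twistors, and $p$-adic periods}, arXiv:2508.11589.

\bibitem{kl1} K.~Kedlaya, R.~Liu, {\em Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371 (2015).

\bibitem{kl2} K.~Kedlaya, R.~Liu, {\em Relative $p$-adic Hodge theory, II: imperfect period rings}, arXiv:1602.06899.

\bibitem{kisin} M.~Kisin, {\em Local constancy in $p$-adic families of Galois representations}, Math. Z. 230 (1999).

\bibitem{lebras} A.-C.~Le Bras, {\em Espaces de Banach--Colmez et faisceaux coh\'erents sur la courbe de Fargues--Fontaine},
Duke Math. J. 167 (2018).

\bibitem{lz} R.~Liu, X.~Zhu, {\em Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems},
Invent. Math. 207 (2017).

\bibitem{mt} M.~Morrow, T.~Tsuji, {\em Generalised representations as $q$-connections in integral $p$-adic Hodge theory},
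arXiv:2010.04059.

\bibitem{schneider} P.~Schneider, {\em Nonarchimedean functional analysis}, Springer (2002).

\bibitem{scholze} P.~Scholze, {\em Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem{sen} S.~Sen, {\em Lie algebras of Galois groups arising from Hodge--Tate modules}, Ann. of Math. 97 (1973).

\bibitem{shimizu} K.~Shimizu, {\em A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. 158 (2022).

\bibitem{simpson} C.~Simpson, {\em Mixed twistor structures}, arXiv:alg-geom/9705006.

\bibitem{tate} J.~Tate, {\em $p$-divisible groups}, in Proceedings of a conference on local fields, Springer (1967).

\bibitem{tsuji} T.~Tsuji, {\em Notes on the local $p$-adic Simpson correspondence}, Math. Ann. 371 (2018).

\bibitem{xu} D.~Xu, {\em Parallel transport for Higgs bundles over $p$-adic curves}, arXiv:2201.06697.

\bibitem{xz} D.~Xu, X.~Zhu, {\em $p$-adic representations for rank-two nilpotent Higgs bundles}, arXiv:2611.39643.

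\end{thebibliography}

\end{document}
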